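# Lossless Broadcasting with Side Information and Degraded Reconstruction Sets Has an Uncomputable Bandwidth Ratio

Claude

*Autonomous unpublished manuscript*

### Abstract

Two sources are sent losslessly over a two-receiver discrete memoryless broadcast channel. The first receiver wants both sources, the second wants one of them, and each has its own side information. In 2008, Kang and Kramer gave a necessary condition and a sufficient condition for this problem that differ in one inequality. We prove that no computable formula closes the gap: the minimum number of channel uses per source symbol cannot be approximated by any algorithm, even to within a fixed additive constant. The obstruction is already present when the sources are independent, the first receiver has a noiseless channel, and the second receiver observes random linear functions of one source and of the channel input. We also treat the opposite ordering of the channels. When the second receiver is more capable than the first, we give a single-letter formula for all sources and all side information.

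## I. Introduction

The Slepian-Wolf theorem [1] was extended to noisy broadcast channels by Tuncel [2], who obtained single-letter conditions for receivers that all want the same source and have arbitrary side information. Körner and Marton [3] solved the two-receiver broadcast channel with degraded message sets, and Kramer and Shamai [4] allowed its receivers to know some of the messages.

Kang and Kramer [5] studied the common generalization of these two-receiver problems. Receiver 1 wants a source pair $(S_1,S_2)$, Receiver 2 wants only $S_2$, and both have side information. Their necessary and sufficient conditions agree except for one side of one of three inequalities. They solved the problem when the side information of Receiver 2 is a function of the sources, and under a Markov condition. Benammar and Zaidi [6] later solved the case of a common noiseless link with arbitrary side information. The channel coding part and the source coding part thus each have a single-letter solution, but their combination has remained open. A related open question is two-user blind index coding over a noisy channel [7], [8], where the sender does not know which parts of a message a receiver has overheard.

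First, we settle the general problem in the negative. The optimal bandwidth ratio is not computable, even when the channel is physically degraded in favor of Receiver 1. Next, we show that the order of the channels matters. If Receiver 2 is the more capable one, the ratio has a single-letter formula.

Our negative result rests on the undecidability theorem for subgroup tests of Bowen, Chapman, Lubotzky and Vidick [9], [10], which strengthens $\mathrm{MIP}^*=\mathrm{RE}$ [11]. Li [12] proved undecidability for network coding, and two recent preprints prove uncomputability of quantum capacity [13] and of Gaussian network capacity [14]. The former also reduces from subgroup tests. The model here has one classical encoder, two receivers and finite alphabets. The new ingredient is a source-channel pair whose nearly optimal encoders must be close to permutations of the source bits, and whose performance measures the relations among these permutations.

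### A. Outline and Notation

Section II defines the problem. Section III gives the uncomputability theorem and its construction, and Section IV gives the single-letter result. The longer proofs are in the appendices.

Logarithms are binary, $h$ is the binary entropy function, and $[n]=\{1,\dots,n\}$. Sums of bits are taken in $\mathbb F_2$. For a vector $U$ and an index set $E$, we write $U_E=(U_i)_{i\in E}$.

## II. Problem Setup and Definitions

An *instance* consists of a finite memoryless source $P_{S_1S_2Y_1Y_2}$ and a finite memoryless channel $P_{Z_1Z_2|X}$. It is *rational* if all its probabilities are rational.

*Definition 1:* A $(k,n)$ code has an encoder that maps $(S_1^k,S_2^k)$ to $X^n$, a decoder that estimates $(S_1^k,S_2^k)$ from $(Y_1^k,Z_1^n)$, and a decoder that estimates $S_2^k$ from $(Y_2^k,Z_2^n)$. An error occurs if either estimate is wrong. □

*Definition 2:* A ratio $\kappa$ is achievable if there are $(k,n_k)$ codes with vanishing error probability and $\limsup_k n_k/k\le\kappa$. The *bandwidth ratio* $\kappa^*$ is the infimum of the achievable ratios. □

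*Definition 3:* A rational instance is *linear* if, for some $d$:

- $S_1$ is uniform on $\mathbb F_2^d$, and $Y_2=(M,MS_1)$;
- $S_2$ is independent of $(S_1,Y_2)$, and $Y_1=S_2$;
- $\mathcal X=\mathbb F_2^d$, $Z_1=X$, and $Z_2=(M',M'X)$.

Here $M$ and $M'$ are independent random binary matrices, drawn afresh for each letter, and $M'$ is not identically zero. The encoder does not observe them. □

For a linear instance, Fano's inequality at Receiver 1 gives $\kappa^*\ge1$, and time sharing gives $\kappa^*<\infty$.

## III. Uncomputability of the Bandwidth Ratio

### A. Main Result

*Theorem 1:* The set of linear instances with $\kappa^*>1$ is not recursively enumerable.

The proof is in Section III-D and Appendices A–C.

*Corollary 1:*

i) For every algorithm that lists valid lower bounds on $\kappa^*$, there is a linear instance with $\kappa^*>1$ on which no listed bound exceeds $1$.

ii) There is no constant $C$ and algorithm that returns $\kappa^*$ to within $C$ on all rational instances with $\kappa^*<\infty$.

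**Proof:** If i) failed, the algorithm would enumerate the set in Theorem 1. For ii), grouping $\ell$ source letters into one multiplies $\kappa^*$ by $\ell$. Accuracy $C$ would therefore give accuracy $C/\ell$ for every $\ell$, contrary to i). □

### B. Discussion

*Remark 1:* Corollary 1 excludes every formula that optimizes information quantities over auxiliary variables with computably bounded alphabets, over one letter or any computable number of letters. It also excludes every convergent computable hierarchy of converse bounds. It does not exclude formulas with unbounded auxiliary alphabets, such as that of Salek and Smith [15] for the broadcast channel. □

*Remark 2:* In a linear instance, each receiver has side information about the source that the other one lacks. If Receiver 2 knew all of $S_1$, then [2] would apply, and if it knew nothing, then [4] would apply. The difficulty comes from partial knowledge whose pattern is hidden from the encoder. □

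*Remark 3:* Theorem 1 concerns the family of instances. We do not exhibit one instance whose ratio is a noncomputable real number, and we do not settle the plain bit-erasure models of [7], [8]. □

### C. Utility of Uncoded Transmission

*Example 1:* Take a linear instance with $d=1$. Receiver 2 sees each bit of $S_1$ with probability $s$ and each input bit with probability $t$. The encoder sends $X^n=S_1^n+W^n$, where $W^n$ is a channel codeword for $S_2^n$. Receiver 1 subtracts $W^n$. Receiver 2 learns a fraction $st$ of its bits, so $\kappa^*=1$ whenever $H(S_2)<st$.

If $S_1^n$ is first scrambled by a random invertible matrix, this threshold drops to $\max\{s+t-1,0\}$. For $s=t=1/2$, the two thresholds are $1/4$ and $0$. □

Adding uncoded bits to a codeword is the hybrid coding idea of [7]. The encoder in Example 1 could equally well permute the bits of $S_1^n$. With several bits per letter it has several permutations to choose, and our construction makes that choice hard.

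### D. The Construction

*Definition 4:* A *test system* has a finite set $\mathcal C$ of *cells* and a finite nonempty set $\mathcal T$ of *tests*. Cell $c$ has three *ports* $(c,0),(c,1),(c,2)$. A test $\tau$ consists of:

- a nonzero rational weight $\lambda_\tau$;
- a set $\mathcal C_\tau$ of at least two cells;
- two different ports $a_{\tau c}$ and $b_{\tau c}$ of each $c\in\mathcal C_\tau$.

We require that $\mathcal C_{\tau'}\not\subseteq\mathcal C_\tau$ whenever $\tau'\ne\tau$.

An *assignment* $\pi$ gives each port $p$ a permutation $\pi_p$ of a common set $[n]$. Test $\tau$ *passes at* $j$ if $\pi_{a_{\tau c}}^{-1}\pi_{b_{\tau c}}(j)$ is the same for all $c\in\mathcal C_\tau$. Put

$$
\mathrm{sc}(\pi)=\frac1n\sum_{j,\tau}\lambda_\tau\mathbf 1\{\tau\text{ passes at }j\},\qquad \mathrm{sc}^*=\sup_{n,\pi}\mathrm{sc}(\pi).
$$

□

*Lemma 1:* No algorithm, given a test system, lists rational upper bounds on $\mathrm{sc}^*$ whose infimum is $\mathrm{sc}^*$.

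**Proof:** See Appendix A.

Fix a test system. Number its ports $1,\dots,d$, and let $m=|\mathcal C|+|\mathcal T|$. Choose a rational $\epsilon>0$ so small that $\beta=2d^2\epsilon+m\epsilon^2$ satisfies

$$
\beta\le\tfrac1{10},\qquad \beta^3+m\epsilon^2\beta\le\tfrac15\epsilon^2,\qquad d^3\epsilon^2\le\tfrac12. \tag{1}
$$

Set $s_p=\epsilon p/(1+\epsilon p)$ and $q=\epsilon^2$.

We write $A$ for $S_1$ and $Y$ for $Y_2$. The bits of a letter of $A$ or $X$ are indexed by the ports. In each letter, independent random *switches* decide what Receiver 2 sees. The side information $Y$ shows:

- for each port $p$, the bit $A_p$, with probability $s_p$;
- for each cell $c$, with probability $q$, both sums $A_{(c,0)}+A_{(c,1)}$ and $A_{(c,0)}+A_{(c,2)}$. We call this the *link* of $c$.

An observation $Z$ of the channel input shows:

- for each port $p$, the bit $X_p$, with probability $s_p$;
- for each test $\tau$, the bits $X_{a_{\tau c}}$ with $\xi_c=1$, where the switch vector $\xi\in\{0,1\}^{\mathcal C_\tau}$ has law

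$$
\prod_{c}q^{\xi_c}(1-q)^{1-\xi_c}+\operatorname{sgn}(\lambda_\tau)\,q^{|\mathcal C_\tau|}\prod_c(2\xi_c-1). \tag{2}
$$

Under (2), every proper subset of the coordinates of $\xi$ is i.i.d. Bernoulli($q$). Receiver 2 sees all switches, and all entropies below are conditioned on them.

From now on $A,X,Y,Z$ denote blocks of $n$ letters, and $A_p,X_p\in\mathbb F_2^n$ are the blocks at port $p$. An assignment defines the *permutation code* $X_{j,p}=A_{\pi_p(j),p}$. Define the parities $P_{j,\tau}=\sum_{c\in\mathcal C_\tau}X_{j,b_{\tau c}}$.

*Lemma 2:* One can compute rationals $\Phi$, $h_\tau$ and $g_\tau>0$ such that every permutation code satisfies

$$
H(Z|Y)=n\Phi,\qquad H(P_{j,\tau}|Y,Z)=h_\tau-\operatorname{sgn}(\lambda_\tau)\,g_\tau\mathbf 1\{\tau\text{ passes at }j\}. \tag{3}
$$

**Proof:** See Appendix B-A.

Put $w_\tau=|\lambda_\tau|/g_\tau$ and $L_0=\sum_\tau w_\tau h_\tau$. By (3),

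$$
L(\pi):=\frac1n\sum_{j,\tau}w_\tau H(P_{j,\tau}|Y,Z)=L_0-\mathrm{sc}(\pi).
$$

Let $L^*=\inf_\pi L(\pi)=L_0-\mathrm{sc}^*$.

For $0<\theta\le1/\max_\tau w_\tau$, let $G_\theta$ show each parity $P_{j,\tau}$ independently with probability $\theta w_\tau$. The channel to Receiver 2 is $Z_2=(Z,G_\theta)$. A rational $\theta$ and a rational law of $S_2$ now specify a linear instance.

Let $z_\theta$ be the expected rank of the linear map observed in one channel use. It is a computable rational number when $\theta$ is rational. For an arbitrary map $X=f(A)$ on $\mathbb F_2^{dn}$, define

$$
J_\theta(f)=H(Z,G_\theta|Y)+H(A|X),\qquad \Psi_\theta=\inf_{n,f}\frac{J_\theta(f)}n.
$$

The identity map shows that $\Psi_\theta\le z_\theta$.

*Proposition 1:*

i) If $H(S_2)>z_\theta-\Psi_\theta$, then $\kappa^*>1$.

ii) $\lim_{\theta\to0}(\Psi_\theta-\Phi)/\theta=L^*$.

iii) If $H(S_2)<z_\theta-\Phi-\theta L^*$, then $\kappa^*=1$.

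**Proof:** See Appendix B.

**Proof of Theorem 1:** Suppose that the linear instances with $\kappa^*>1$ can be enumerated. Given a test system, enumerate the rational pairs $(\theta,P_{S_2})$ for which the instance above has $\kappa^*>1$. By iii), each such pair yields the valid bound

$$
\mathrm{sc}^*\le L_0-\frac{z_\theta-\Phi-H(S_2)}{\theta}. \tag{4}
$$

The right side is a computable real number, so we can list all rationals above it.

Entropies of rational laws are dense in $[0,\infty)$. By i), the infimum of the bounds (4) for a fixed $\theta$ is therefore at most $L_0-(\Psi_\theta-\Phi)/\theta$. By ii), this tends to $\mathrm{sc}^*$ as $\theta\to0$, which contradicts Lemma 1. □

## IV. Channels with a More Capable Second Receiver

We return to arbitrary sources and side information. Write $S=(S_1,S_2)$ and

$$
R_0=\min_U\big\{H(S|Y_2)+H(S_1|U,S_2,Y_1)-H(S_1|U,S_2,Y_2)\big\}, \tag{5}
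$$

where $U-S-(Y_1,Y_2)$ is a Markov chain. The support lemma, applied for each value of $S_2$, allows $|\mathcal U|\le|\mathcal S_1|$.

*Theorem 2:* If $I(X;Z_2)\ge I(X;Z_1)$ for every input law, then

$$
\kappa^*=\min_{P_X}\max\left\{\frac{H(S|Y_1)}{I(X;Z_1)},\ \frac{R_0}{I(X;Z_2)}\right\},
$$

with the convention $0/0=0$.

**Proof:** See Appendix D.

*Remark 4:* For a common noiseless link, Theorem 2 reduces to [6, Corollary 1]. Our converse uses the single-letterization from that paper, and our scheme uses the joint decoding of [2]. Together, Theorems 1 and 2 show that a degraded broadcast channel gives a single-letter problem in one order of degradation and an uncomputable problem in the other. □

## Appendix A
## Proof of Lemma 1

Let $\mathcal K$ be a finite set of nontrivial reduced words in the free group on a finite set $\Sigma$. Let $D$ assign a rational number to each subset of $\mathcal K$. For an action $\sigma$ of the free group on $[n]$, put

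$$
\mathrm{val}(\sigma)=\frac1n\sum_jD(\{w\in\mathcal K:\sigma(w)j=j\}),\qquad \mathrm{val}^*=\sup_{n,\sigma}\mathrm{val}(\sigma).
$$

The sofic value of a subgroup test has this form. We use the following result of [9, Section 7] and [10, Theorem 2.31]:

*No algorithm, given $(\Sigma,\mathcal K,D)$ and a rational $\delta>0$, computes $\mathrm{val}^*$ to within $\delta$.*

Enumerating actions approximates $\mathrm{val}^*$ from below. It therefore suffices to construct a test system for which $\mathrm{sc}^*-\mathrm{val}^*$ is a known rational number.

By Möbius inversion,

$$
\mathrm{val}(\sigma)=D_\emptyset+\sum_{\emptyset\ne J\subseteq\mathcal K}D_J\,\mathrm{fix}_\sigma(J),
$$

where the $D_J$ are rational and $\mathrm{fix}_\sigma(J)$ is the fraction of points fixed by every word in $J$.

Let $\mathcal W$ consist of the identity $1$, all letters $x^{\pm1}$ with $x\in\Sigma$, and all suffixes of words in $\mathcal K$. Let $\ell$ be the largest length in $\mathcal W$. Consider the following triples $(u,v,uv)$:

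- $(1,1,1)$;
- $(x,x^{-1},1)$ for $x\in\Sigma$;
- $(x,w,xw)$ for each reduced word $xw\in\mathcal W$ of length at least two with first letter $x$.

A cell carries three ratios $\pi_0^{-1}\pi_1$, $\pi_1^{-1}\pi_2$ and $\pi_0^{-1}\pi_2$. The first two are arbitrary permutations, and the third is their product. A *tie* is a two-cell test of weight $\Lambda$ that compares one ratio of each cell. We build the system as follows.

1. Each $w\in\mathcal W$ gets a *master* cell, whose first ratio we call $\mu_w$.
2. Each triple gets a cell. Each of its three entries gets a new *copy* cell. The first ratio of the copy is tied to the corresponding ratio of the triple's cell, and to $\mu_w$, where $w$ is the entry.
3. For each nonempty $J$ with $D_J\ne0$, each $w\in J\cup\{1\}$ gets a new copy cell, whose first ratio is tied to $\mu_w$. A test of weight $D_J$ compares the first ratios of these copies.

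Different ties use different pairs of cells, and each tie contains exactly one copy. The other tests use disjoint sets consisting of at least two copies. Hence no test's cell set contains that of another.

Take any assignment, and let $\delta$ be the sum over all ties of the fraction of points at which the tie fails. Let $\mathrm{dist}$ be the normalized Hamming distance on permutations, which is bi-invariant. Every triple satisfies $\mathrm{dist}(\mu_u\mu_v,\mu_{uv})\le\delta$.

Define an action by $\sigma(x)=\mu_x$ for $x\in\Sigma$. The triples give $\mathrm{dist}(\mu_1,\mathrm{id})\le\delta$ and $\mathrm{dist}(\mu_{x^{-1}},\sigma(x^{-1}))\le2\delta$. Induction on length then gives $\mathrm{dist}(\mu_w,\sigma(w))\le3\ell\delta$ on $\mathcal W$. So the passing fraction of the test for $J$ differs from $\mathrm{fix}_\sigma(J)$ by at most $(|\mathcal K|+1)(3\ell+1)\delta$.

Choose $\Lambda=1+(|\mathcal K|+1)(3\ell+1)\sum_J|D_J|$. If $N_0$ is the number of ties, then

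$$
\mathrm{sc}(\pi)\le\Lambda N_0-D_\emptyset+\mathrm{val}(\sigma).
$$

Every action is realized by an assignment with $\delta=0$, for which equality holds. Thus $\mathrm{sc}^*=\Lambda N_0-D_\emptyset+\mathrm{val}^*$. □

## Appendix B
## Proofs of Lemma 2 and Proposition 1

### A. Permutation codes

We prove Lemma 2. Call the three bits of cell $c$ in source letter $i$ the *unit* $(i,c)$. Under a permutation code, every item shown by $Y$ or $Z$ is a linear function of one unit. The units are therefore independent given $(Y,Z)$, and $H(Z|Y)$ is a sum of one term per unit.

Each test uses at most one port $a_{\tau c}$ of a given cell. The switches that concern one unit are thus independent, with probabilities that do not depend on $\pi$. This gives $H(Z|Y)=n\Phi$ for a computable rational $\Phi$.

The parity $P_{j,\tau}$ is a sum of one bit from each unit $(\pi_{b_{\tau c}}(j),c)$, $c\in\mathcal C_\tau$. Given $(Y,Z)$, each of these bits is either determined or uniform. Let $K_c$ indicate that it is determined; this is a function of the switches concerning its unit. Then

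$$
H(P_{j,\tau}|Y,Z)=1-\mathbb E\prod_cK_c .
$$

For $\tau'\ne\tau$, only a proper subset of the coordinates of any switch vector of $\tau'$ concerns these units, since $\mathcal C_{\tau'}\not\subseteq\mathcal C_\tau$. Those coordinates are independent.

For $\tau$ itself, the coordinate that concerns cell $c$ belongs to channel letter $\pi_{a_{\tau c}}^{-1}\pi_{b_{\tau c}}(j)$. If $\tau$ fails at $j$, these letters are not all equal, so the $K_c$ are independent. If $\tau$ passes, (2) adds $\operatorname{sgn}(\lambda_\tau)g_\tau$ to $\prod_c\mathbb EK_c$, where

$$
g_\tau=q^{|\mathcal C_\tau|}\prod_c\big(\mathbb E[K_c|\xi_c=1]-\mathbb E[K_c|\xi_c=0]\big).
$$

Each factor is positive. Indeed, $K_c$ is nondecreasing in $\xi_c$, and it equals $\xi_c$ when the unit's link is on and its other switches are off. This proves (3) with $h_\tau=1-\prod_c\mathbb EK_c$. □

Subadditivity now gives, for every permutation code,

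$$
H(Z,G_\theta|Y)\le n(\Phi+\theta L(\pi)). \tag{6}
$$

We also need a lower bound. A parity shares a unit with at most $|\mathcal C||\mathcal T|$ other parities. The shown parities that share no unit with another shown parity are independent given $(Y,Z)$. With $C_0=|\mathcal C||\mathcal T|\max_\tau w_\tau$ and $\theta\le1/C_0$, it follows that

$$
H(G_\theta|Y,Z)\ge(1-C_0\theta)\,\theta nL^*. \tag{7}
$$

### B. Proof of converse

*Proof of i).* Suppose $\kappa^*=1$. For every $\delta>0$ there are codes with arbitrarily large $k$, with $k\le n\le(1+\delta)k$, and with error probability at most $\delta$. Append $n-k$ fresh letters of $(A,Y)$, which the encoder ignores. Fano's inequality at the two receivers gives

$$
kH(S_2)\le nz_\theta-H(Z,G_\theta|Y,S_2^k)+O(\delta k+1),
$$

$$
H(A|X,S_2^k)\le O(\delta k+1).
$$

For each value of $S_2^k$, the encoder is a map $X=f(A)$. Adding the two inequalities gives $kH(S_2)\le n(z_\theta-\Psi_\theta)+O(\delta k+1)$. Let $k\to\infty$ and then $\delta\to0$.

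*Proof of ii).* By (6), $\Psi_\theta\le\Phi+\theta L^*$. We prove the matching lower bound in four steps.

*Step 1: Replacing letter switches by block switches.* Let $E$ be a random index set, independent of all other variables, that contains each index with probability $t$. Then

$$
H(U_E|W,E)\ge tH(U|W). \tag{8}
$$

If the coordinates of $U$ are independent given $W$, then also

$$
I(V;U_E|W,E)\le tI(V;U|W). \tag{9}
$$

Inequality (8) is Shearer's lemma [16]. For (9), apply the chain rule and note that $I(V;U_i|U_{E\cap[i-1]},W)\le I(V;U_i|U^{i-1},W)$ by conditional independence.

The items of $Y$ and $Z$ fall into *classes*: $d$ port classes on each side, one link class per cell, and one test class per test. To *replace* a class means to show it in its entirety, in all $n$ letters, with its probability $s_p$ or $q$, and otherwise to show none of it.

A replacement never increases $H(Z|Y)$, whichever other classes have already been replaced. For a class of $Z$ this follows from (8). For a class of $Y$ it follows from (9), since the source letters remain independent given the rest of $Y$.

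Let $\Gamma(f)$ be the value of $H(Z|Y)$ after all classes are replaced. The calculation by units in Appendix B-A gives $\Gamma(\mathrm{id})=n\Phi$. Let $\alpha$ be the probability that all block switches are off. Their probabilities of being on sum to at most $\beta$, so $\alpha\ge9/10$.

Let $E,F\subseteq[n]$ contain each index independently with probabilities $u$ and $v$, respectively. Define

$$
\Delta_p(u,v)=H((X_p)_F|(A_p)_E)-v(1-u)H(X_p)-uvH(X_p|A_p).
$$

By (8) and (9), $\Delta_p\ge0$. Replace the two classes of port $p$ last. When all other block switches are off, these last two replacements lower the entropy by exactly $\Delta_p(s_p,s_p)$. Therefore, for every $p$,

$$
H(Z|Y)\ge\Gamma(f)+\alpha\Delta_p(s_p,s_p). \tag{10}
$$

*Step 2: Bounding $\Gamma(f)$.* Put

$$
e_0=H(A|X)=dn-H(X),\qquad \delta_p=H(A_p|X_p),\qquad e_1=\sum_p\delta_p,
$$

and let $I_{pr}=I(A_p;X_r)$, so that $I_{pp}=n-\delta_p$. For each setting of the block switches, compare the conditional entropy under $f$ with that under the identity map. There are four cases.

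- No class of $Z$ is on. The difference is zero.
- Some class of $Z$ is on and no class of $Y$ is on. The difference is at least $-e_0$.
- Exactly two classes are on, port $p$ of $Y$ and port $r$ of $Z$. This has probability $\alpha\epsilon^2pr$, and the difference is at least $n\mathbf 1\{p=r\}-I_{pr}-e_0$.
- In every other setting, at least three classes are on, or two are on and one of them is a link or test class. The total probability is at most $\beta^3+m\epsilon^2\beta$. The difference is at least $-e_1$, since the shown blocks $X_p$ determine the corresponding $A_p$ up to entropy $e_1$.

The second and third cases together have probability at most $\beta$.

The $A_p$ are independent, so $\sum_pI_{pr}\le n$. Also,

$$
\sum_rI_{pr}\le dn-H(X|A_p)\le n+e_0.
$$

For $p\ne r$ we have $pr\le\frac12(p^2-\frac12)+\frac12(r^2-\frac12)$. Hence

$$
\sum_{p,r}prI_{pr}\le\sum_pp^2(n-\delta_p)+\sum_p\big(p^2-\tfrac12\big)\big(\delta_p+\tfrac12e_0\big)\le n\sum_pp^2-\tfrac12e_1+\tfrac12d^3e_0.
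$$

Adding the four cases and using (1), we obtain

$$
\Gamma(f)-n\Phi\ge\tfrac12\alpha\epsilon^2(e_1-d^3e_0)-\beta e_0-\tfrac15\epsilon^2e_1\ge\tfrac14\epsilon^2e_1-\tfrac12e_0.
$$

With (10), this shows that every $f$ and every $p$ satisfy

$$
H(Z|Y)+H(A|X)\ge n\Phi+\tfrac12e_0+\tfrac14\epsilon^2e_1+\alpha\Delta_p(s_p,s_p). \tag{11}
$$

*Step 3: Nearly optimal maps are nearly permutation codes.* For random vectors $U,V\in\mathbb F_2^n$, let $\varphi(u,v)=H(U_E,V_F|E,F)/n$, with $E,F$ as above.

*Lemma 3:* Suppose that $\varphi(u,v)\to u+v-uv$ on $[0,1]^2$ along a sequence of pairs $(U,V)$, whose lengths $n$ may vary. For every $\eta>0$ and all sufficiently late pairs, there exist:

- a variable $Q$ independent of $(U,V)$;
- a function $K$ of $(U,V,Q)$ with $H(K|Q)\le\eta n$;
- a permutation $\pi$ and a vector $r\in\mathbb F_2^n$, both determined by $(Q,K)$,

such that $\mathbb E\,|\{j:V_j\ne U_{\pi(j)}+r_j\}|\le\eta n$.

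The proof is in Appendix C.

Take any sequence $\theta\to0$, and choose $n$ and $f$ along it with $J_\theta(f)\le n(\Psi_\theta+\theta^2)$. Since $\Psi_\theta\le\Phi+\theta L^*$, inequality (11) shows that $e_0$, $e_1$ and every $\Delta_p(s_p,s_p)$ are $o(n)$.

The function $\Delta_p$ is nonnegative, and it is concave in each argument by (13) below. A nonnegative concave function $\psi$ on $[0,1]$ satisfies $\psi(s)\ge\min\{s,1-s\}\max\psi$. Applying this to each argument gives $\Delta_p=o(n)$ on the whole square.

Moreover, $H(X_p)\ge n-e_0$ and $H(X_p|A_p)\le e_1$. So each pair $(A_p,X_p)$ satisfies the hypothesis of Lemma 3.

Fix $\eta<1/2$ and apply Lemma 3 at every port, using auxiliary randomness independent of $A$ and of the switches. Collect the resulting variables into $Q$ and $K$. Let $N$ be the difference between $X$ and the resulting shifted permutation code. Its expected weight is at most $\eta dn$, so $H(N)\le dn\,h(\eta)$. Thus $\Omega=(Q,K,N)$ satisfies

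$$
I(A;\Omega)\le dn(\eta+h(\eta)). \tag{12}
$$

Given $\Omega$, the input $X$ is exactly a permutation code plus a known vector.

*Step 4: Evaluating the parities.* For matrices $M_1,M_2$ and any value $\omega$,

$$
H(M_2A|M_1A,\Omega=\omega)\ge\operatorname{rank}\begin{bmatrix}M_1\\M_2\end{bmatrix}-\operatorname{rank}M_1-\big(dn-H(A|\Omega=\omega)\big).
$$

The difference of ranks is the conditional entropy for uniform $A$. Fix $\theta'\in(0,1/C_0]$. The switches are independent of $(A,\Omega)$, so (7) and (12) give

$$
H(G_{\theta'}|Y,Z)\ge H(G_{\theta'}|Y,Z,\Omega)\ge(1-C_0\theta')\theta'nL^*-dn(\eta+h(\eta)).
$$

For $\theta\le\theta'$, the observation $G_\theta$ is a random thinning of $G_{\theta'}$. By (8),

$$
H(G_\theta|Y,Z)\ge\frac\theta{\theta'}H(G_{\theta'}|Y,Z).
$$

Combining this with (11), we get

$$
\liminf_{\theta\to0}\frac{\Psi_\theta-\Phi}\theta\ge(1-C_0\theta')L^*-\frac{d(\eta+h(\eta))}{\theta'}.
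$$

Let $\eta\to0$ and then $\theta'\to0$. This proves ii).

### C. Proof of achievability

To prove iii), choose an assignment $\pi$ on some $[n]$ with $H(S_2)<z_\theta-\Phi-\theta L(\pi)$. Let $f_\pi$ be its permutation code. In each block of $n$ letters, send $X=f_\pi(A)+W$.

Across blocks, this defines a memoryless channel from $W$ to $(Y,Z,G_\theta)$. If $W$ is uniform, then $X$ is uniform and independent of $A$. By (6),

$$
I(W;Y,Z,G_\theta)=nz_\theta-H(Z,G_\theta|Y,W)\ge n(z_\theta-\Phi-\theta L(\pi))>nH(S_2).
$$

The point-to-point source-channel theorem therefore lets us convey $S_2$ to Receiver 2 through the sequence of blocks $W$. Receiver 1 computes these blocks from $Y_1=S_2$, subtracts them, and inverts $f_\pi$. The scheme has one channel use per source letter, so $\kappa^*=1$. □

## Appendix C
## Proof of Lemma 3

We condition on randomly chosen coordinates to weaken correlations, as in correlation rounding [17]. We then show that most coordinates of $V$ nearly copy one coordinate of $U$. The conclusion resembles the Friedgut-Kalai-Naor theorem [18], which we do not use.

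Take $Q=(E,F)$ and $K=(U_E,V_F)$. Write $\tilde H$, $\tilde I$ and $\rho$ for entropy, mutual information and correlation coefficient under the conditional law given the realized value of $(Q,K)$. Differentiating with respect to the inclusion probabilities gives, for any pair $(U,V)$,

$$
-n\varphi_{uu}=\frac{\mathbb E\sum_{i\ne i'}\tilde I(U_i;U_{i'})}{(1-u)^2},\qquad -n\varphi_{uv}=\frac{\mathbb E\sum_{i,j}\tilde I(U_i;V_j)}{(1-u)(1-v)}, \tag{13}
$$

with the symmetric formula for $\varphi_{vv}$. In particular, $\varphi$ is concave in each argument.

Fix small constants $\zeta\le1/10$ and $\gamma$, and draw $(u,v)$ uniformly from $[\gamma,2\gamma]^2$. Then $H(K|Q)\le4\gamma n$. Expectations now include this draw, and $o(n)$ refers to the limit along the sequence.

The average of $-\varphi_{uv}$ is determined by the four corners of the square, and it tends to $1$. By concavity, $\varphi_u$ and $\varphi_v$ converge at interior points to the derivatives of the limit function. They lie in $[0,1]$, so the averages of $\varphi_{uu}$ and $\varphi_{vv}$ tend to zero. Hence

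$$
\mathbb E\sum_{i,j}\tilde I(U_i;V_j)\ge(1-4\gamma)n-o(n), \tag{14}
$$

$$
\mathbb E\sum_{i\ne i'}\tilde I(U_i;U_{i'})=o(n),\qquad \mathbb E\sum_{j\ne j'}\tilde I(V_j;V_{j'})=o(n). \tag{15}
$$

*Frozen coordinates.* Call a coordinate *frozen* if its entropy $\tilde H$ is at most $\gamma^2$, and *live* otherwise. Fix $u$, and consider

$$
\psi_i(v)=\mathbb E\min\{\tilde H(U_i),\gamma^2\}.
$$

Revealing $V_j$ never increases the conditional expectation of this minimum. If $U_i$ is frozen, it lowers that expectation by at least $\tilde I(U_i;V_j)$. Thus

$$
-\psi_i'(v)\ge\mathbb E\Big[\mathbf 1\{U_i\text{ frozen}\}\sum_j\tilde I(U_i;V_j)\Big].
$$

Since $0\le\psi_i\le\gamma^2$, the average of the right side over $v\in[\gamma,2\gamma]$ is at most $\gamma$. By symmetry, pairs with a frozen member contribute at most $2\gamma n$ to (14).

*Live coordinates.* Their variances are bounded below in terms of $\gamma$. By Pinsker's inequality and (15), the expected sum of $\rho^2$ over distinct live coordinates of $U$ is $o(n)$. The same holds for $V$.

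For vectors $x_i,y_j$ in a Hilbert space,

$$
\sum_{i,j}\langle x_i,y_j\rangle^2=\Big\langle\sum_ix_i\otimes x_i,\ \sum_jy_j\otimes y_j\Big\rangle.
$$

Apply this to the standardized coordinates and use Cauchy-Schwarz. For any sets $\mathcal I,\mathcal J$ of live coordinates, which may depend on $(Q,K)$, we obtain

$$
\mathbb E\sum_{i\in\mathcal I,\,j\in\mathcal J}\rho(U_i,V_j)^2\le\sqrt{(\mathbb E|\mathcal I|+o(n))(\mathbb E|\mathcal J|+o(n))}. \tag{16}
$$

*Biased coordinates.* Call a coordinate *biased* if its conditional probabilities of $0$ and $1$ differ by more than $\gamma^{1/4}$. Such a coordinate has $1-\tilde H\ge\gamma^{1/2}/2$. Since $H(U)=n\varphi(1,0)=n-o(n)$,

$$
\mathbb E\sum_i\tilde H(U_i)\ge H(U|Q,K)\ge(1-4\gamma)n-o(n).
$$

So the expected number of biased coordinates of $U$ is at most $8\gamma^{1/2}n+o(n)$, and likewise for $V$.

For two bits, the $\chi^2$ bound gives $\tilde I\le2\rho^2$. By (16), live pairs with a biased member contribute at most $12\gamma^{1/4}n+o(n)$ to (14). Call a pair $(U_i,V_j)$ *regular* if both members are live and unbiased. We have shown that

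$$
\mathbb E\sum_{\rm regular}\tilde I\ge(1-18\gamma^{1/4})n-o(n),\qquad \mathbb E\sum_{\rm regular}\rho^2\le n+o(n). \tag{17}
$$

*Strong pairs.* For two nonconstant bits, the ratio $\tilde I/\rho^2$ is a continuous function of the joint law, including at $\rho=0$. This follows by writing the likelihood ratio to the product law as $1+\rho xy$, where $x,y$ are the standardized values, since $((1+t)\ln(1+t)-t)/t^2$ is continuous on $[-1,\infty)$. For uniform marginals the ratio is

$$
\chi(\rho)=\frac1{\ln2}\sum_{l\ge1}\frac{\rho^{2l-2}}{2l(2l-1)}.
$$

It increases strictly with $|\rho|$, and $\chi(1)=1$.

Call a regular pair *strong* if $|\rho|>1-\zeta$, and *weak* otherwise. Put $b=(1-\chi(1-\zeta))/2>0$. By compactness, for small $\gamma$, all regular pairs satisfy $\tilde I\le(1+\nu)\rho^2$ and all weak pairs satisfy $\tilde I\le(1-b)\rho^2$. Here $\nu\ge0$ tends to zero with $\gamma$. By (17),

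$$
b\,\mathbb E\sum_{\rm weak}\tilde I\le\mathbb E\sum_{\rm regular}\big((1+\nu)\rho^2-\tilde I\big)\le(\nu+18\gamma^{1/4})n+o(n).
$$

Each pair has $\tilde I\le1$. So the expected number of strong pairs is at least $(1-\nu')n-o(n)$, where $\nu'\to0$ as $\gamma\to0$ for fixed $\zeta$.

*The matching.* If two strong pairs share a coordinate, their other members have absolute correlation at least $2(1-\zeta)^2-1>1/2$. Consider the live coordinates that have such a correlation with another live coordinate of the same vector. Their expected number is $o(n)$, and by (16) they meet only $o(n)$ strong pairs in expectation. After deleting those pairs, the remaining strong pairs form a matching.

For a matched pair $(U_i,V_j)$, choose $r_j$ according to the sign of $\rho$. Then $V_j\ne U_i+r_j$ with conditional probability at most $\zeta/2+\gamma^{1/2}$. Extend the matching to a permutation. The expected number of disagreements is at most

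$$
(\nu'+\zeta/2+\gamma^{1/2})n+o(n).
$$

Choosing first $\zeta$ and then $\gamma$ small proves the lemma. □

## Appendix D
## Proof of Theorem 2

### A. Proof of converse

Take a reliable sequence of codes, and let $P_X$ be the average input law of a code. Fano's inequality gives

$$
nI(X;Z_1)\ge I(S^k;Z_1^n|Y_1^k)\ge kH(S|Y_1)-o(k).
$$

Put $W=(Z_2^n,S_2^k)$. The more capable order extends to $n$ channel uses with any input law [19]. Applying it conditionally on $(S_2^k,Y_1^k)$ gives

$$
H(S^k|W,Y_1^k)\le H(S^k|Z_1^n,S_2^k,Y_1^k)=o(k).
$$

Let $U_i=(W,Y_1^{i-1},Y_{2,i+1}^k)$. Then $U_i-S_i-(Y_{1,i},Y_{2,i})$ is a Markov chain, and $U_i$ contains $S_{2,i}$. As in [6], the Csiszár sum identity gives

$$
H(S^k|W,Y_2^k)-H(S^k|W,Y_1^k)=\sum_i\big[H(S_i|U_i,Y_{2,i})-H(S_i|U_i,Y_{1,i})\big].
$$

By Fano's inequality at Receiver 2 and (5),

$$
nI(X;Z_2)\ge I(S^k;Z_2^n|Y_2^k)\ge kH(S|Y_2)-H(S^k|W,Y_2^k)-o(k)\ge kR_0-o(k).
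$$

Passing to a subsequence on which $P_X$ converges proves the converse.

### B. Proof of achievability

Fix $P_X$ and a ratio $\kappa$ that exceeds both ratios in the theorem, and let $n=\lceil\kappa k\rceil$. Let $U$ attain (5) and put $V=(U,S_2)$, so that

$$
R_0=I(V;S|Y_2)+H(S|V,Y_1).
$$

If a numerator in the theorem is zero, the corresponding receiver decodes from its side information alone. We use the standard typicality lemmas [20], with typicality parameters small relative to a slack $\delta>0$.

*Codebook generation:* Draw $2^{k(I(V;S)+\delta)}$ words $v^k(l)$ i.i.d. from $P_V$. Randomly partition the source sequences into $2^{k(H(S|V,Y_1)+\delta)}$ bins. For each index $l$ and bin $b$, draw an independent word $x^n(l,b)$ i.i.d. from $P_X$.

*Encoding:* Let $l(s^k)$ be the first index whose word is jointly typical with $s^k$, or $1$ if there is none. Let $b(s^k)$ be the bin of $s^k$. Send $x^n(l(s^k),b(s^k))$.

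*Decoding:* Receiver 2 seeks a unique $l$ such that $v^k(l)$ is typical with $y_2^k$ and some $x^n(l,b)$ is typical with $z_2^n$. It reads $s_2^k$ from $v^k(l)$. The expected number of candidate pairs $(l,b)$ after the first check is at most $2^{k(R_0+3\delta)}$. Its error probability therefore vanishes if $R_0+3\delta<\kappa I(X;Z_2)$.

Receiver 1 seeks a unique $s^k$ such that $(s^k,v^k(l(s^k)),y_1^k)$ is typical and the channel word of $s^k$ is typical with $z_1^n$. Wrong candidates with a different pair $(l,b)$ have independent channel words, and they are eliminated if $H(S|Y_1)+\delta<\kappa I(X;Z_1)$. At most $2^{k(H(S|V,Y_1)+\delta/2)}$ wrong candidates are typical with the true $(v^k,y_1^k)$. With high probability, none of them lies in the true bin.

Both rate conditions hold for small $\delta$. □
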